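# The bifurcation set of a polynomial map: an exact criterion and the limits of computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the bifurcation set of a real or complex polynomial map in all dimensions, with no hypothesis at infinity. We deduce that this set is semialgebraic in the real case and algebraic in the complex case. For real maps with $m$-dimensional fibres, we settle the problem of computing it for every $m\neq4$. There is an algorithm if $m\le 3$, and there is none if $m\ge5$. In particular, it is undecidable whether $0$ is a bifurcation value of a rational polynomial in six real variables without critical points.

## 1. Introduction

Let $X\subset\mathbb R^N$ be a closed semialgebraic $C^\infty$ submanifold of dimension $n$ without boundary, for example $X=\mathbb R^n$. Let $f:X\to\mathbb R^p$ be a polynomial map, and put $m=n-p\ge0$ and $F_t=f^{-1}(t)$.

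The *bifurcation set* $B(f)$ consists of the values having no neighbourhood over which $f$ is a trivial $C^\infty$ fibration (the empty fibre is allowed). It is closed and contains the closure $\Delta$ of the set of critical values. The difficulty is to find the rest of $B(f)$, which comes from infinity.

Dias, Tanabé and Tibăr [DTT] call finding $B(f)$ for $p>1$ or $n>2$ "an unreached ideal". The problem is also described as open in [DJT] and [El].

### Previous results

*Supersets.* The theorems of Thom and Verdier [Ve] place $B(f)$ inside a proper algebraic subset. Regularity conditions at infinity give sharper supersets [Ra, KOS], and rational arcs make such supersets computable [JK, DT, DTT].

*Exact criteria.* These are known when the fibres are complex curves [Su, HL, Ng, JT2], real curves [TZ, JT1] or real surfaces [IN2]. They are also known for complex polynomials with isolated singularities at infinity [Par, ST]. In any dimension, Ishikawa and Nguyen [IN1] characterize the weaker property of being a Serre fibration. Meigniez [Me] gives bundle criteria for general submersions. In particular, a submersion whose fibres are all diffeomorphic to $\mathbb R^m$ is a bundle [Pal, Me]. Having connected, mutually diffeomorphic fibres is not sufficient in general [JT3, BF].

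*Exact algorithms.* These are known for polynomials $\mathbb R^2\to\mathbb R$ [CP, DJT].

### New results

Put $\rho(x)=|x|^2$. For $c\notin\Delta$, call $R$ *admissible for $c$* if $\rho|_{F_c}$ has no critical value in $[R,\infty)$. All large $R$ are admissible, by the semialgebraic Sard theorem. Since $\rho$ is proper, an admissible $R$ remains a regular value of $\rho|_{F_t}$ for $t$ near $c$. Set
$$P_t=F_t\cap\{\rho\le R\},\qquad E_t=F_t\cap\{\rho\ge R\},\qquad W_t=F_t\cap\{R\le\rho\le R'\},$$
where $R'>R$ is admissible for $t$. Thus $W_t$ is a compact cobordism from the link at infinity of $F_c$ to that of $F_t$. Up to diffeomorphism it does not depend on $R'$.

A manifold $E$ with compact boundary is an *open collar* if it is diffeomorphic to $\partial E\times[0,\infty)$. A compact cobordism $(W;L,L')$ is an *h-cobordism* if both $L\hookrightarrow W$ and $L'\hookrightarrow W$ are homotopy equivalences. Manifolds may be empty or disconnected.

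**Theorem A (criterion).** *Let $c\notin\Delta$ and let $R$ be admissible for $c$. The following are equivalent.*

1. *$c\notin B(f)$.*
2. *$E_t$ is an open collar for all $t$ near $c$.*

*If $m\ne4$, they are also equivalent to each of the following.*

3. *$W_t$ is an h-cobordism for all $t$ near $c$.*
4. *$f$ is a topologically trivial fibration over a neighbourhood of $c$.*

**Theorem B (computation).** *The set $B(f)$ is semialgebraic. There is an algorithm which, given $X$ and $f$ over $\mathbb Q$ with $m\le3$, outputs a quantifier-free formula for $B(f)$.*

**Theorem C (undecidability).**

1. *Fix $p\ge1$ and $n\ge p+5$. The set of $f\in\mathbb Q[x_1,\dots,x_n]^p$ with $0\notin B(f)$ is many-one equivalent to the halting problem. It remains undecidable among maps without critical points. For $p=1$ one may assume in addition that $B(f)\subset\{0,1\}$.*
2. *Fix $n\ge7$. It is undecidable whether $B(f)=\emptyset$, even for $f\in\mathbb Q[x_1,\dots,x_n]$ without critical points and with $B(f)\subset\{0\}$.*

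So for $n-p\ge5$ no effective refinement of the methods of [JK, DT, DTT] can be exact. The same holds for any regularity condition at infinity that can be effectively written as a first-order formula over $\mathbb R$.

**Theorem D (complex maps).** *Let $X\subset\mathbb C^N$ be a smooth affine variety of pure dimension $p+k$, and let $f:X\to\mathbb C^p$ be polynomial. Then $B(f)$ is Zariski closed. If $k\ne2$, $c\notin\Delta$ and $R$ is admissible for $c$, the following are equivalent.*

1. *$c\notin B(f)$.*
2. *$f$ is a Serre fibration over a neighbourhood of $c$.*
3. *$P_t\hookrightarrow F_t$ is a homotopy equivalence for all $t$ near $c$.*

We do not decide whether $B(f)$ is computable for real fibre dimension $4$, or for complex fibre dimension at least $2$. Section 7 discusses dimension four.

We use standard differential topology freely. We also use the effective forms of quantifier elimination, decomposition into connected components, and triangulation of semialgebraic sets [BPR].

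## 2. The collar criterion

In this section $R$ need not be admissible. The sets $P_t$ and $E_t$ are defined by the same formulas.

**Lemma 2.1.** *Let $S\subset\mathbb R^p\setminus\Delta$ be a connected submanifold such that $R$ is a regular value of $\rho|_{F_t}$ for all $t\in S$. If $f^{-1}(S)\to S$ is smoothly (respectively, topologically) locally trivial, then the manifolds $E_t$, $t\in S$, are all diffeomorphic (respectively, homeomorphic).*

*Proof.* For $t\in S$ near $t_0$, Ehresmann's theorem gives a smooth family of open embeddings of a neighbourhood of $P_{t_0}$ into $F_t$, carrying $P_{t_0}$ onto $P_t$. Compose with a local trivialization and move $t$ along a path. This gives an isotopy in $F_{t_0}$ of a neighbourhood of the compact set $P_{t_0}$. Its restriction to $P_{t_0}$ extends to an ambient isotopy; in the topological case this is [EK, Corollary 1.2]. Hence $(F_t,P_t)\cong(F_{t_0},P_{t_0})$. ∎

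**Proposition 2.2.** *Suppose that $c\notin\Delta$, that $R$ is a regular value of $\rho|_{F_c}$, and that $E_c$ is an open collar. Then $c\notin B(f)$ if and only if $E_t$ is an open collar for all $t$ near $c$.*

The proof uses fibrewise engulfing, an idea from the work of Palmeira and Meigniez [Pal, Me].

*Proof.* Necessity is Lemma 2.1. For sufficiency, write $F=F_c=P_c\cup(L\times[0,\infty))$, where $L=\partial P_c$, and put $N_r=P_c\cup(L\times[0,r])$. Let $C$ be a small closed cube centred at $c$, and set
$$M=f^{-1}(C),\qquad A_0=M\cap\{\rho\le R\}.$$

Ehresmann's theorem trivializes a neighbourhood of $A_0$ over $C$, compatibly with $A_0$. By shrinking the collar, $F$ embeds in any neighbourhood of $N_0$, fixing $N_0$. So there is an open embedding over $C$,
$$\kappa_1:F\times C\to M,\qquad \kappa_1(N_0\times C)=A_0 .$$
Put $A=\kappa_1(\operatorname{int}N_1\times C)$, an open subset of $M$.

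A *compression* is a smooth isotopy $(h_\tau)_{0\le\tau\le1}$ of $M$ that starts at the identity, preserves each fibre, has compact support in $M\setminus A_0$, and satisfies $h_\tau(A)\subset A$ for all $\tau$. Compressions can be composed. They can also be *damped*: for smooth $\chi:C\to[0,1]$, the maps $x\mapsto h_{\tau\chi(f(x))}(x)$ form a compression.

Write $K_S=K\cap f^{-1}(S)$. Call a compact set $S\subset C$ *compressible* if for every compact $K\subset M$ there is a compression with $h_1(K_S)\subset A$. We note two facts.

* If $h_1(K_S)\subset A$, the same holds with $S$ replaced by a neighbourhood of $S$. Indeed, $f(K\setminus h_1^{-1}(A))$ is compact and misses $S$.
* A union of two compressible sets is compressible. First compress $K$ over one set, and then compress the image of $K$ over the other.

**Step 1: points are compressible.** Fix $t\in C$ and $K$. By uniqueness of collars, there is a diffeomorphism $E_t\cong L\times[0,\infty)$ that agrees with $\kappa_1$ on $L\times[0,2]$. Let $r$ be its second coordinate, and let $r_0\ge1$ bound $r$ on $K\cap E_t$. Take the vector field $-\chi(r)\partial_r$, where $\chi\ge0$ has compact support in $(0,\infty)$ and is positive on $[1/2,r_0]$.

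Extend it to a compactly supported field on $M\setminus A_0$ tangent to the fibres. In fibres near $F_t$, it points strictly into $A$ along the compact frontier of $A$. Multiply it by a nonnegative bump function of $f$ supported near $t$. Its flow for a sufficiently long time is the required compression.

**Step 2: $C$ is compressible.** We show by induction on dimension that every coordinate box $S\subset C$ is compressible. Write $S=S'\times I$, with $I$ a compact interval, and fix $K$.

Each slice $S'\times\{a\}$ is compressible. By the first fact and compactness, there are a subdivision $a_0<\dots<a_q$ of $I$ and compressions $h^i$ with
$$h^i_1\bigl(K_{S'\times[a_{i-1},a_i]}\bigr)\subset A .$$
Let $K'$ be the union of $K$ and the supports of the $h^i$. By both facts, there are a compression $g$ and a small $\delta>0$ such that $g_1(K'_{S'\times\{a\}})\subset A$ whenever $a\in I$ is within $\delta$ of some $a_i$.

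Now damp $h^i$ by a function of $a$ that is supported in $(a_{i-1},a_i)$ and equals $1$ on $[a_{i-1}+\delta,a_i-\delta]$. The damped compressions have disjoint supports and preserve $K'$. Let $h$ be their composite. For $x\in K_S$, either $h_1(x)\in A$, or $h_1(x)$ is a point of $K'$ whose coordinate $a$ is within $\delta$ of some $a_i$. In both cases $g_1h_1(x)\in A$.

**Step 3: the trivialization.** We construct open embeddings $\kappa_j:F\times C\to M$ over $C$ such that
$$\kappa_{j+1}=\kappa_j\ \text{ on }N_j\times C,\qquad \kappa_{j+1}(N_{j+1}\times C)\supset M\cap\{\rho\le j\}.$$
Given $\kappa_j$, let $K=\kappa_j(N_{j+1}\times C)\cup(M\cap\{\rho\le j\})$. Choose a compression with $h_1(K)\subset A$. It is the identity on $\kappa_j(N_\delta\times C)$ for some $0<\delta<1$.

Take a diffeomorphism of $F$ supported in $\operatorname{int}N_{j+1}$ that maps $N_j$ onto $N_\delta$. Transport it by $\kappa_j$ and extend by the identity to a diffeomorphism $\theta$ of $M$. Then $\theta$ preserves both $K$ and $\kappa_j(N_{j+1}\times C)$. Therefore $H=\theta^{-1}h_1\theta$ is the identity on $\kappa_j(N_j\times C)$ and maps $K$ into $\kappa_j(N_{j+1}\times C)$. Put $\kappa_{j+1}=H^{-1}\kappa_j$.

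The limit of the $\kappa_j$ is a bijective local diffeomorphism $F\times C\to M$ over $C$. ∎

## 3. Proof of Theorem A

We use two known results about a compact smooth cobordism $(W;L,L')$ of dimension $m$.

**(H1)** *If $m\ge5$ and $W$ is an h-cobordism, then $W\setminus L'$ is diffeomorphic to $L\times[0,\infty)$.* This is Stallings' weak h-cobordism theorem [St]; see also [HJ]. It requires neither simple connectivity nor vanishing torsion.

**(H2)** *If $m\le3$ and both boundary inclusions induce bijections on $\pi_0$ and isomorphisms on all fundamental groups, then $W\cong L\times[0,1]$.* For $m\le2$ this follows from the classification of manifolds. For $m=3$ it follows from [He1, Theorem 10.2] and Perelman's proof of the Poincaré conjecture, with Livesay's theorem [Li] covering $L=\mathbb{RP}^2$.

**Lemma 3.1.** *If $E=W\cup(L'\times[0,\infty))$ is homeomorphic to $L\times[0,\infty)$, then $W$ is an h-cobordism.*

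*Proof.* Using the two product structures, choose $a$ and then $b$ so large that
$$U_0=E\ \supset\ U_1=L'\times[0,\infty)\ \supset\ U_2=L\times[a,\infty)\ \supset\ U_3=L'\times[b,\infty).$$
The inclusions $U_2\subset U_0$ and $U_3\subset U_1$ are homotopy equivalences. So $U_2\subset U_1$ has a left and a right homotopy inverse, and is an equivalence. Hence so is $U_1\subset U_0$. Thus $L$, $L'$ and $W$ all include into $E$ by homotopy equivalences. ∎

If $R$ is admissible for $c$, the gradient flow of $\rho$ makes $E_c$ an open collar. Proposition 2.2 then gives (1)⇔(2).

Likewise, $E_t$ is $W_t$ with an open collar attached to its outer boundary. So it is diffeomorphic to $W_t$ minus that boundary. The implication (1)⇒(4) is trivial, and (4)⇒(3) follows from Lemmas 2.1 and 3.1. For $m\ne4$, (H1) and (H2) give (3)⇒(2). This proves Theorem A. ∎

## 4. Proof of Theorem B

Write $W(t,R,R')=F_t\cap\{R\le\rho\le R'\}$. Let $\Omega\subset\mathbb R^{p+2}$ consist of the triples with $R<R'$ such that $f$ has no critical point on $W(t,R,R')$, and $(t,R)$ and $(t,R')$ are regular values of $(f,\rho)$.

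The set $\Omega$ is semialgebraic, and it is open because $\rho$ is proper. By Ehresmann's theorem, the diffeomorphism type of the cobordism $W(t,R,R')$ is constant on each of the finitely many components of $\Omega$. Call a component *good* if this cobordism minus its outer boundary is an open collar. Let $\Omega^+$ be the union of the good components.

Theorem A says that $c\notin B(f)$ if and only if:

> $(\ast)$ $c\notin\Delta$, and there are $R$ admissible for $c$ and $\varepsilon>0$ such that every $t$ with $|t-c|<\varepsilon$ has an admissible $R'$ with $(t,R,R')\in\Omega^+$.

This is a first-order condition, so $B(f)$ is semialgebraic.

To compute $B(f)$ it suffices to identify the good components. Choose a rational point in each component and triangulate the corresponding $(W;L,L')$. Let $m\le3$. By Lemma 3.1 and (H2), we must test whether both boundary inclusions are bijective on $\pi_0$ and $\pi_1$. The test on $\pi_0$ is immediate. So assume $W$ and $L$ connected, and consider $i:\pi_1L\to\Gamma=\pi_1W$.

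Fundamental groups of compact manifolds of dimension at most $3$ are residually finite, by [He2] and geometrization. Their word problem is therefore solvable uniformly from a presentation: enumerate consequences of the relations and finite quotients in parallel.

Let $H$ be the image of $i$. The compact manifold $W\cup_LW$ has fundamental group $\Gamma*_H\Gamma$. An element of $\Gamma$ lies in $H$ exactly when its two copies in this amalgam are equal. Testing the generators decides whether $i$ is onto. If it is, search in parallel for an inverse homomorphism and for a nontrivial element of the kernel. Exactly one search terminates. Treat $L'$ in the same way. This proves Theorem B. ∎

**Corollary 4.1.** *For $m\ge5$, an algorithm produces from $(X,f)$ over $\mathbb Q$ a decreasing sequence of semialgebraic sets that is eventually equal to $B(f)$. In particular, the condition $0\notin B(f)$ is recursively enumerable.*

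*Proof.* A component is good exactly when $W$ deformation retracts onto each of $L$ and $L'$. If such retractions exist, they can be taken piecewise linear with rational data, and exhaustive search finds them. At each stage, apply $(\ast)$ with the good components found so far. ∎

**Remark 4.2.** The coefficients of $f$ can be included among the coordinates of $\Omega$. So for fixed $n,p,d$, the set $\{(f,c):\deg f\le d,\ c\in B(f)\}$ is semialgebraic over $\mathbb Q$. By Theorem C, if $n-p\ge5$ then no algorithm produces a formula for it from $d$.

## 5. Proof of Theorem C

For part 1, we encode a word problem in a hypersurface of a fixed open subset of $\mathbb R^5$. We then turn the hypersurface into a polynomial on $\mathbb R^6$.

Encoding group presentations by handles goes back to Markov and Novikov (see [FHK]), and Nabutovsky [Na] brought such arguments into real algebraic geometry. The substitutions used below are affine modifications in the sense of [KZ].

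### 5.1. From a hypersurface to a polynomial

Let $\xi\in\mathbb R^4$ and $v\in\mathbb R$. Let $g(\xi)$ and
$$b(\xi,v)=v^\ell+\sum_{j\le\ell-2}b_j(\xi)v^j,\qquad \ell\text{ odd},$$
be polynomials, each having $0$ as a regular value. Put
$$Y=\{g\ne0\}\times\mathbb R,\qquad V=Y\cap\{b=0\}.$$
Define polynomials in $(\xi,u,x)\in\mathbb R^6$ by
$$s=g(\xi)+g(\xi)^2u,\qquad q=1+s+s^2x,\qquad f=q^\ell+\sum_{j\le\ell-2}b_j(\xi)\,q^js^{\ell-j}.\tag{5.1}$$

**Lemma 5.1.** *The polynomial $f$ has no critical points, and $B(f)\subset\{0,1\}$. Moreover:*

*(a) if $(Y,V)$ is diffeomorphic to $(V\times\mathbb R,V\times0)$, then $0\notin B(f)$;*

*(b) if $0\notin B(f)$, then $V\hookrightarrow Y$ is a homotopy equivalence.*

*Proof.* We have $f\equiv1+\ell s \pmod{s^2}$. So on $\{s=0\}$ we have $f=1$ and $df=\ell\,ds$. The form $ds$ never vanishes, because $\partial_us=g^2$, and $ds=dg$ where $g=0$.

On $\{s\ne0\}$, the map
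$$(\xi,u,x)\mapsto(y,\sigma)=\bigl((\xi,q/s),\,s^\ell\bigr)$$
is a diffeomorphism onto $Y\times\mathbb R^*$. Indeed, one solves successively for $s$, $u$ and $x$. In these coordinates $f$ becomes
$$\varphi(y,\sigma)=\sigma\,b(y).$$
The function $\varphi$ is a submersion, and it is trivial over $\mathbb R^*$ with fibre $Y\setminus V$. Over $\mathbb R\setminus\{1\}$ the maps $f$ and $\varphi$ are isomorphic. This proves the first assertion.

(a) In product coordinates $y=(y',\tau)\in V\times\mathbb R$, we have $b=\mu\tau$ with $\mu$ smooth and nowhere zero. The diffeomorphism $(y',\tau,\sigma)\mapsto(y',\sigma\mu,\sigma\mu\tau)$ onto $V\times\mathbb R^*\times\mathbb R$ trivializes $\varphi$.

(b) If $0\notin B(f)$, then $\varphi$ is a fibre bundle over $\mathbb R$. So the inclusion of its zero fibre, $V\times\mathbb R^*\hookrightarrow Y\times\mathbb R^*$, is a homotopy equivalence. ∎

### 5.2. The fixed data

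Fix a finitely presented group $G_0$ whose set of trivial words is many-one equivalent to the halting problem. Boone's construction, applied to a universal Turing machine, gives one [Ro, Chapter 12].

Take a finite connected simplicial $2$-complex with fundamental group $G_0$, and map it to $\mathbb R^4$ in general position. Only finitely many points are identified. So the image $K$ has fundamental group the free product of $G_0$ and a free group.

Let $O$ be a bounded open neighbourhood of $K$ that retracts onto $K$. By Weierstrass approximation, choose $g\in\mathbb Q[\xi]$ negative on $K$ and positive on the frontier of $O$. After adding a small rational constant, $0$ is a regular value of $g$. Let $U$ be the component of $\{g\ne0\}$ containing $K$. Then $U\subset O$, and hence
$$G_0\hookrightarrow G:=\pi_1U.$$
Represent the generators of $G_0$ by fixed rational polygonal loops in $U$ with a common base point.

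Next we build a model hypersurface. Let $T=S^1\times D^3\subset\mathbb R^5$ and $Q=T\times[-1,1]$, and let $a$ generate $\pi_1T$.

Attach an embedded $1$-handle to the top of $T\times(-\infty,0]$, inside a small ball in $\operatorname{int}Q$. The new top boundary $V_1$ has free fundamental group $\langle a,z\rangle$. Here $z$ runs once over the handle and stays in the small ball.

The part $Q^+$ of $Q$ above $V_1$ is $T\times[0,1]$ minus a neighbourhood of an arc. By general position, $\pi_1Q^+=\langle a\rangle$, and $z$ is trivial in this group. Choose an embedded circle $\gamma\subset\operatorname{int}V_1$ representing
$$aza^{-1}z^{-2}.$$
It is null-homotopic in the $5$-manifold $Q^+$. By general position it bounds a neatly embedded disc there, lying in $\operatorname{int}Q$. Attach a tubular neighbourhood of this disc as a $2$-handle, and round corners.

The resulting region is $\{\beta\le0\}$ for a smooth function $\beta:T\times\mathbb R\to\mathbb R$ that has $0$ as a regular value and equals $v$ outside a compact subset of $\operatorname{int}Q$.

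### 5.3. The hypersurface of a word

Let $w$ be a word in the generators of $G_0$. Let $\iota:T\to U$ be an embedding whose core circle represents the conjugacy class of $w$. Define $\beta_\iota:\mathbb R^5\to\mathbb R$ to be $\beta\circ(\iota^{-1}\times\mathrm{id})$ on $\iota(T)\times\mathbb R$, and $v$ elsewhere. Put
$$Q_\iota=\iota(T)\times[-1,1],\qquad V_\iota=Y\cap\{\beta_\iota=0\}.$$

**Lemma 5.2.** *If $w=1$, then $(Y,V_\iota)$ is diffeomorphic to $(Y,Y\cap\{v=0\})$. If $w\ne1$, then $V_\iota\hookrightarrow Y$ is not a homotopy equivalence.*

*Proof.* Only the component $U\times\mathbb R$ of $Y$ matters. The part $V'$ of $V_\iota$ in this component is obtained from the $4$-manifold $U$ by a $0$-surgery and a $1$-surgery. Hence
$$\pi_1V'=\langle G,z\mid wzw^{-1}=z^2\rangle .$$
The loop $z$ is null-homotopic in $Y$.

Suppose $w\ne1$. Put $\Lambda=\mathbb Z[1/2]$ if $w$ has infinite order, and $\Lambda=\mathbb Z/(2^k-1)$ if $w$ has order $k\ge2$. Then
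$$\pi_1V'=G*_{\langle w\rangle}\bigl(\Lambda\rtimes\langle w\rangle\bigr),$$
where $w$ acts on $\Lambda$ by doubling and $z$ is the nonzero element $1\in\Lambda$. The factors of an amalgam inject. So $z$ is a nontrivial element of the kernel of $\pi_1V'\to\pi_1Y$.

Suppose $w=1$. After the $0$-surgery, the attaching circle of the $2$-handle is homotopic to $z^{-1}$. Homotopic embedded circles in a $4$-manifold are isotopic. So the attaching circle is isotopic to one meeting the belt sphere of the $1$-handle transversely in one point. The two handles therefore cancel, whatever the framing [Mi, §5].

Consequently there is a diffeomorphism $e$ from $U\times[-1,0]$ onto the region between $U\times\{-1\}$ and $V'$, equal to the identity on $U\times\{-1\}$ and outside a compact set. The embeddings
$$\xi\mapsto e(\xi,r)-(0,r),\qquad -1\le r\le0,$$
form a compactly supported isotopy from $U\times0$ to $V'$ in $U\times\mathbb R$. Isotopy extension finishes the proof. ∎

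### 5.4. Effective algebraic approximation

**Lemma 5.3.** *An algorithm computes from $w$ a rational polynomial $b$ as in §5.1 such that $(Y,V)$ is diffeomorphic to $(Y,V_\iota)$ for some embedding $\iota$ representing $w$.*

*Proof.* For functions on $Q\subset\mathbb R^6$ put $\|h\|=\max_Q(|h|+|\nabla h|)$, with the gradient taken along $Q$. Fix a rational $\eta>0$ with $|\beta|+|\nabla\beta|>2\eta$ on $Q$. Fix also a rational polynomial $\beta_0$ with $\|\beta-\beta_0\|<\eta$. The data $g$, $\eta$, $\beta_0$ and the polygonal loops are finite and independent of $w$, so they can be built into the algorithm.

*Finding $\iota$.* Concatenation gives a semialgebraic loop $S^1\to U$, defined over $\mathbb Q$, representing $w$. Enumerate rational polynomial maps until one is found that embeds $T$ in $U$ and whose core circle is joined to this loop by a straight-line homotopy in $U$. These conditions are first-order, hence decidable.

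The search terminates. The loop can be approximated by a smooth embedded circle, that circle has trivial normal bundle, and a tubular embedding of $T$ can be $C^1$-approximated by rational polynomials.

*Finding $b$.* Enumerate rational polynomials $b(\xi,v)$ until one satisfies the following decidable conditions:

(i) $b$ is a positive constant times $v^\ell+\sum_{j\le\ell-2}b_j(\xi)v^j$, with $\ell$ odd;

(ii) $\partial_vb>0$ on $\mathbb R^5\setminus\operatorname{int}Q_\iota$;

(iii) $\|b\circ(\iota\times\mathrm{id})-\beta_0\|<\eta$.

To see that such a $b$ exists, write $y=(\xi,v)$ and take a rational $r$ with $Q_\iota\subset\{|y|\le r/2\}$. Let $P$ be a rational polynomial sufficiently $C^1$-close to $\beta_\iota$ on $\{|y|\le2r\}$, and put
$$b=P+v\,(|y|^2/r^2)^k .$$
The added term is odd in $v$, so (i) holds for large $k$. It tends to $0$ in $C^1(Q_\iota)$, which gives (iii). Its $v$-derivative is at least $(|y|/r)^{2k}$. This is nonnegative everywhere, and for large $k$ it exceeds $|\partial_vP|$ on $\{|y|\ge2r\}$. Since $\partial_vP$ is close to $1$ on $\{|y|\le 2r\}\setminus\operatorname{int}Q_\iota$, condition (ii) follows.

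*Correctness.* Let $b$ be any polynomial satisfying (i)–(iii), and put $b^\lambda=(1-\lambda)\beta_\iota+\lambda b$ for $0\le\lambda\le1$. By (ii), $\partial_vb^\lambda>0$ outside $\operatorname{int}Q_\iota$. By (iii), $b^\lambda$ has no critical zero in $Q_\iota$. By (i), the set $Z=\{(\lambda,\xi,v):b^\lambda=0\}$ is proper over $\xi$-space.

A partition of unity therefore gives a time-dependent vector field $\zeta_\lambda$ satisfying
$$\partial_\lambda b^\lambda+db^\lambda(\zeta_\lambda)=0\quad\text{on }Z,$$
which is a multiple of $\partial_v$ outside $\operatorname{int}Q_\iota$ and whose support is proper over $\xi$-space. Each trajectory stays over the compact set $\iota(T)$ or on one vertical line. So the flow is complete and preserves $Y$. It carries $\{\beta_\iota=0\}$ onto $\{b=0\}$. Finally, divide $b$ by the constant in (i). ∎

### 5.5. Proof of part 1

Given $w$, compute $b$ by Lemma 5.3 and define $f_w$ by (5.1). By Lemmas 5.1 and 5.2, $f_w$ has no critical points, $B(f_w)\subset\{0,1\}$, and
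$$0\notin B(f_w)\iff w=1\text{ in }G_0 .$$

For general $n$ and $p$, use the map $(x,x',x'')\mapsto(f_w(x),x')$ on $\mathbb R^6\times\mathbb R^{p-1}\times\mathbb R^{n-p-5}$. It is trivial near $0$ if $w=1$. Conversely, if it is trivial near $0$, restrict it over the line $x'=0$. The proof of Lemma 5.1(b) is unaffected by the extra Euclidean factor, so $w=1$.

Thus the halting problem reduces to the condition $0\notin B(f)$. Corollary 4.1 gives the reverse reduction. ∎

### 5.6. Proof of part 2

We use three classical results.

* There is a computable sequence of finite presentations of groups $\Gamma_i$ with $H_1(\Gamma_i)=H_2(\Gamma_i)=0$ for which triviality is undecidable (Novikov; see [FHK]).
* Every such group is the fundamental group of a smooth homology $5$-sphere. After connected sum with a homotopy sphere, this homology sphere bounds a compact contractible smooth manifold [Ke].
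* Homotopy spheres of dimensions $5$ and $6$ are standard. A compact contractible smooth $6$-manifold with simply connected boundary is a disc [Mi, §9].

Doubling the contractible manifold embeds the homology sphere in $S^6$. We may assume that it passes through both poles. Approximating a defining function, we obtain a rational polynomial $P$ with the following properties: it vanishes at both poles, $0$ is a regular value of $P|_{S^6}$, and $\Sigma=S^6\cap\{P=0\}$ is a homology sphere with $\pi_1\Sigma\cong\Gamma_i$.

Isomorphism of finitely presented groups is recursively enumerable, and the other conditions are decidable. So such a $P$ can be computed from $i$.

Stereographic projection and clearing the positive denominator give $b\in\mathbb Q[y_1,\dots,y_6]$. It has $0$ as a regular value, $b(0)=0$, and $V=\{b=0\}$ is diffeomorphic to $\Sigma$ minus a point. Define a polynomial on $\mathbb R^6\times\mathbb R$ by
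$$f(x,s)=b(sx)/s .$$
Where $s\ne0$, it is $b(y)/s$ in the coordinates $(y,s)=(sx,s)$. Also $f(x,0)=db_0(x)$ is a nonzero linear form. So $f$ has no critical points. The identity $f(\lambda x,s/\lambda)=\lambda f(x,s)$ shows that $B(f)\subset\{0\}$.

Suppose $B(f)=\emptyset$. Then $f^{-1}(0)$ is contractible. The map $f^{-1}(0)\to V$, $(x,s)\mapsto sx$, has the section $y\mapsto(y,1)$. Hence $\Gamma_i=\pi_1V=1$.

Conversely, suppose $\Gamma_i=1$. By van Kampen's theorem and Mayer–Vietoris, both sides of $\Sigma$ in $S^6$ are contractible. They are therefore discs, and by the disc theorem the pair $(S^6,\Sigma)$ is standard. Diffeomorphisms of $(S^6,S^5)$ act transitively on pairs of distinct points of $S^5$. So some diffeomorphism $\psi$ of $\mathbb R^6$ fixes $0$ and carries $\{y_1=0\}$ onto $V$.

Write $b\circ\psi=\mu y_1$, with $\mu$ smooth and nowhere zero. The map $(x,s)\mapsto(\psi(sx)/s,s)$ extends smoothly across $s=0$. It is a diffeomorphism, with inverse constructed in the same way from $\psi^{-1}$. It pulls $f$ back to $\mu(sx)x_1$, which is the first coordinate of the diffeomorphism
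$$(x,s)\mapsto\bigl(\mu(sx)\,x,\ s/\mu(sx)\bigr).$$
Hence $B(f)=\emptyset$. Both directions persist after adding dummy variables. ∎

## 6. Proof of Theorem D

**Algebraicity.** The set $\Delta$ is algebraic. Over any irreducible locally closed subvariety of $\mathbb C^p\setminus\Delta$, the map $f$ is smoothly locally trivial above a dense Zariski open subset. This standard fact follows from a normal crossings compactification, generic smoothness and Ehresmann's theorem.

By Noetherian induction and refinement, $\mathbb C^p\setminus\Delta$ has a finite Whitney stratification by connected smooth locally closed subvarieties, over each of which $f$ is smoothly locally trivial. We show that $B(f)\setminus\Delta$ is a union of strata.

Let $c$ lie in a stratum $S$, and let $R$ be admissible for $c$. Choose an open ball $D\ni c$, disjoint from $\Delta$, such that $R$ is a regular value of $\rho|_{F_t}$ for all $t\in D$. Put
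$$Z=\{t\in D: E_t\text{ is not an open collar}\}.$$

The connected components of the intersections of the strata with $D$ form a finite partition of $D$. This partition satisfies the frontier condition: the closure in $D$ of each piece is a union of pieces [GWPL, Chapter II, §5]. By Lemma 2.1, $Z$ is a union of pieces.

The piece $S_0$ containing $c$ therefore misses $Z$, and is either contained in $\overline Z$ or disjoint from it. Proposition 2.2 gives $B(f)\cap S_0=\overline Z\cap S_0$. Hence $B(f)\cap S$ is open and closed in $S$. So $B(f)$ is constructible and closed, and thus Zariski closed.

**The criterion.** The implication (1)⇒(2) is clear.

Assume (2), and let $D$ be a small ball about $c$. For $t\in D$, the inclusions $F_t\subset f^{-1}(D)$ and $P_t\subset f^{-1}(D)\cap\{\rho\le R\}$ are homotopy equivalences. So is $P_c\subset F_c$. Condition (3) follows.

Assume (3). Since $m=2k\ne4$, it suffices by Theorem A to show that $W=W_t$ is an h-cobordism. Let $L$ and $L'$ be its inner and outer boundaries. Excision gives $H_*(W,L)=0$. If $k=0$, then $W$ is empty. If $k=1$, each component of $W$ is an orientable surface of Euler characteristic $0$ containing exactly one circle of $L$, so $W$ is a product.

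For $k\ge3$ we follow the argument of Lê and Ramanujam [LR]. A small Morse perturbation of $\rho|_{F_t}$ is strictly plurisubharmonic, so its indices are at most $k$. Turning it upside down, $P_t$ is built from $L$, and $W$ is built from $L'$, by handles of index at least $k\ge3$. Hence the inclusions
$$L\subset P_t,\qquad W\subset P_t\cup W,\qquad L'\subset W$$
are bijective on $\pi_0$ and $\pi_1$. By (3), the same holds for $L\subset W$.

Work in one component, with fundamental group $\pi$. Excision gives
$$H_*(W,L;\mathbb Z\pi)=H_*(P_t\cup W,P_t;\mathbb Z\pi)=0 .$$
So $L\subset W$ is a homotopy equivalence, by Whitehead's theorem. Poincaré–Lefschetz duality now gives $H_*(W,L';\mathbb Z\pi)=0$, so $L'\subset W$ is a homotopy equivalence too. ∎

## 7. Dimension four

Let $V\subset\mathbb K^N$ be a smooth algebraic set through $0$, where $\mathbb K=\mathbb R$ or $\mathbb C$. Its deformation to the tangent space,
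$$X=\{(x,t):t\ne0,\ tx\in V\}\cup(T_0V\times0),$$
is smooth. The function $f=t$ is a submersion on $X$, with $F_0=T_0V$ and $F_t\cong V$ for $t\neq0$. This has two consequences.

First, let $V$ be Ramanujam's contractible affine surface, which is not homeomorphic to $\mathbb C^2$ [Ram]. Then condition (3) of Theorem D holds at $0$, while condition (1) fails. So the restriction $k\ne2$ is necessary.

Second, let $V$ be real of dimension $4$. By Palmeira's theorem, $0\notin B(f)$ exactly when $V$ is diffeomorphic to $\mathbb R^4$. Extending Theorem B to $m=4$ would therefore give an algorithm recognizing the standard $\mathbb R^4$ among smooth real algebraic sets. Conversely, by §4, an algorithm recognizing four-dimensional semialgebraic open collars would extend Theorem B to $m=4$.
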